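# Height growth for rational surface maps over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the arithmetic degree of every Zariski dense orbit of a dominant rational surface map over the function field of a complex curve. It equals the first dynamical degree unless the orbit, or its image in the base of an invariant fibration, has bounded height. This settles the function field form of the Kawaguchi–Silverman conjecture in dimension two. It also gives the degree growth of wandering curves under rational maps of complex surfaces.

## 1. Introduction

Under a rational function of one variable of degree $d\ge2$, the heights along an orbit either stay bounded or grow like $d^n$ [CS]. Kawaguchi and Silverman [KS] conjectured an extension to any dominant rational map $f:X\dashrightarrow X$ over $\overline{\mathbf Q}$. It says that if $x$ has a well defined, Zariski dense orbit, then the *arithmetic degree*
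$$\alpha_f(x)=\lim_{n\to\infty}h(f^n(x))^{1/n}$$
exists and equals the first dynamical degree $\lambda_1$ of $f$. Here $h\ge1$ is an ample height. Matsuzawa, Sano and Shibata [MSS, §3] asked when this equality holds over function fields. We answer their question for surfaces.

Two difficulties arise. The first is that function fields lack the Northcott property. A dense orbit can have bounded height, a phenomenon related to isotriviality in [Ba], [CH], [GV1]. This can also happen in just one coordinate: under $(s,y)\mapsto(s^2,y^3)$, the point $(t,2)$ has a dense orbit and arithmetic degree $2<\lambda_1$ [MSS].

The second difficulty is indeterminacy. A point over a function field is a section of a family of surfaces, and its image loses height each time the section meets the indeterminacy locus. One must exclude orbits that keep doing this often enough to lower their growth rate. Our main result says that only the first difficulty produces exceptions. Let $\lambda_2$ denote the topological degree of $f$.

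**Theorem 1.1.** *Let $K$ be the function field of a complex curve, and $f$ a dominant rational self-map of a smooth projective surface $X$ over $\overline K$. Suppose that $x\in X(\overline K)$ has a well defined, Zariski dense orbit of unbounded height. Then $\alpha_f(x)$ exists and equals $\lambda_1$, with one exception. If there is a dominant rational map $\pi$ from $X$ to a curve that semiconjugates $f$ to a map of degree $\lambda_1$, and the points $\pi(f^n(x))$ have bounded height, then $\alpha_f(x)=\lambda_2/\lambda_1$.*

Over function fields, [MSS] gives the upper bound by $\lambda_1$, and equality for sufficiently positive sections that avoid all indeterminacy. Polarized endomorphisms and Hénon maps were treated by Gauthier and Vigny [GV1], [GV2], and hyperbolic automorphisms by Zhang [Zh]. Over $\overline{\mathbf Q}$, the conjecture for surfaces was proved by Matsuzawa and Wang [MW] when $\lambda_2=\lambda_1^2$, and by Xie [Xi] when $\lambda_2<\lambda_1$. In those two ranges our proof is a short variant of theirs. The main work concerns the remaining range $\lambda_1\le\lambda_2<\lambda_1^2$, which includes the general plane map with a single point of indeterminacy.

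The theorem has a purely geometric consequence.

**Corollary 1.2.** *Let $f$ be a dominant rational self-map of a smooth complex projective surface, and $C$ an irreducible curve whose successive images $C_n$ are distinct curves. Then*
$$\lim_{n\to\infty}\big(\deg(f^n|_C)\,\deg C_n\big)^{1/n}=\lambda_1,$$
*unless $C$ lies in a fiber of an invariant fibration whose base map has degree $\lambda_1$.*

The heights along an orbit that grows too slowly reproduce the nef eigenclass $\theta$ of $f^*$. Our proof turns on the intersection of $\theta$ with the canonical class. If it is positive, the orbit satisfies a first order differential equation. Otherwise the Galois closures of the iterates of $f$ cannot be of general type, unless $\theta$ is already the class of a fibration. Proofs of Vojta's conjecture were announced very recently [OA], [Pe]. Its function field case would rule out the first alternative, but we do not use it.

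Section 2 collects background. Section 3 reduces both results to a statement about slow orbits. Section 4 treats maps with an invariant fibration or foliation. Sections 5 and 6 deal with the two alternatives just described.

## 2. Background

Write $K=\mathbf C(B)$ and $k=\overline K$. We replace $K$ by a finite extension whenever convenient. As $k$ is abstractly isomorphic to $\mathbf C$, results about complex surfaces apply over $k$. Fix a nonconstant $t\in K$ and write $u'=du/dt$. Let $H$ be a very ample class on $X$, with height $h\ge1$, and put
$$x_n=f^n(x),\qquad h_n=h(x_n),\qquad \lambda=\lambda_1,\qquad \mu=\lambda_2/\lambda_1\le\lambda.$$

### 2.1. Classes on surfaces

We follow [BFJ]. A *Cartier class* is a real numerical class on some smooth blowup, or *model*, of $X$, identified with its pullbacks. A *Weil class* $\alpha$ is a family of classes $\alpha_{X'}$ on all models, compatible with pushforward. Equivalently, it is a linear form on Cartier classes. Pseudoeffective Weil classes of bounded degree $\alpha\cdot H$ form a compact set in the weak topology.

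A Weil class is *nef* if every $\alpha_{X'}$ is. Then
$$\alpha=\alpha_X-\sum a_iE_i,\qquad a_i\ge0,\qquad \sum a_i^2\le\alpha_X^2,$$
where the $E_i$ are the total exceptional classes of the points of $X$, infinitely near points included. Points with $a_i>0$ are *base points* of $\alpha$. Nef classes thus lie in the $L^2$ completion of the Cartier classes, where the Hodge index theorem holds. Nonzero nef classes with zero intersection are proportional, and any three nef classes satisfy
$$\alpha^2\,(\beta\cdot\gamma)\le2(\alpha\cdot\beta)(\alpha\cdot\gamma).\tag{2.1}$$

A curve $C$ defines the Weil class $[C]$ of its strict transforms. If the $C_j$ are distinct irreducible curves, or reduced curves with degrees tending to infinity, then every cluster point of $[C_j]/\deg C_j$ is nef. Dominant rational maps act functorially by pullback and pushforward, preserving Cartier classes and nef classes.

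**Theorem 2.1** [BFJ, §3]. *If $\mu<\lambda$, there are nef classes $\theta,\theta^-$ with $\theta\cdot H=\theta\cdot\theta^-=1$ such that*
$$f^*\theta=\lambda\theta,\qquad f_*\theta=\mu\theta,\qquad\theta^2=0,$$
*and $\lambda^{-n}f^n_*\alpha\to(\alpha\cdot\theta)\theta^-$ in $L^2$, uniformly for nef $\alpha$ of bounded degree.*

A *fiber class* is a positive multiple of the class of a fiber of a morphism from a model onto a curve.

**Lemma 2.2.** *A nonzero nef Cartier class $\alpha$ orthogonal to infinitely many curves is a fiber class.*

*Proof.* Any sufficiently large collection of these curves satisfies a relation $D_+\equiv D_-$ between nonzero effective divisors without common components. Then $D_+^2\ge0$, so each connected component of $D_+$ is proportional to $\alpha$ by the Hodge index theorem. Three disjoint collections give three pairwise disjoint connected divisors with proportional classes. Such divisors are multiples of fibers of a morphism to a curve [To, Theorem 2.1]. ∎

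### 2.2. Limits of heights

Call an ultrafilter $\omega$ on $\mathbf N$ *generic* if $\lim_\omega h_n=\infty$ and no curve contains $x_n$ for $\omega$-most $n$. The height machine shows that
$$Z_\omega\cdot\alpha=\lim_\omega h_\alpha(x_n)/h_n$$
is a well defined linear form on Cartier classes, nonnegative on effective ones. So $Z_\omega$ is a nef class of degree one, which we call the *limit class*. The same definition applies to any sequence of $K$-points. For an orbit, $f_*Z_\omega$ is proportional to $Z_{\omega+1}$, and
$$\lim_\omega h_{n+N}/h_n=f^N_*Z_\omega\cdot H.\tag{2.2}$$

### 2.3. Foliations

A *lift* of $f$ is a rational self-map $\tilde f$ of a surface $Y$ with $p\circ\tilde f=f\circ p$ for some dominant $p:Y\dashrightarrow X$. We need the following consequence of the Favre–Pereira classification.

**Theorem 2.3** [FP, Theorem A and §4]. *If $\lambda_2>1$ and $f$ preserves a foliation, then some lift of $f$ either preserves a fibration or is an affine endomorphism of an abelian surface or of $\mathbf G_m^2$.*

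We also use reduction of singularities in dimension three.

**Theorem 2.4** ([MP]; see also [RR, Theorem A and the discussion following it]). *A foliation by curves on a complex projective threefold has a smooth birational modification on which all but finitely many singular points have non-nilpotent linear part.*

## 3. Slow orbits

Assume the hypotheses of Theorem 1.1. There is a constant $c>0$ with
$$c\,h_n\le h_{n+1}\le c^{-1}h_n.\tag{3.1}$$
The upper bound is standard. The lower bound holds off a curve because $f^*H$ is big. It also holds on each component of that curve not contracted by $f$, and a contracted component contains at most one $x_n$. So in proving Theorem 1.1 we may replace $f$ by an iterate and $x$ by any $x_n$.

The closed sets of the *Kolchin topology* on $X(k)$ are defined by algebraic differential equations. This topology is Noetherian by the Ritt–Raudenbush theorem. The next lemma is the argument of [BGT] applied to it.

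**Lemma 3.1.** *After such a replacement, each Kolchin closed set either contains the whole orbit or contains $x_n$ only for a set of $n$ of density zero.*

*Proof.* Let $V$ be minimal among the closed subsets of the orbit that are visited with positive upper density. By Poincaré recurrence, $V\cap f^{-r}V$ is also visited with positive upper density for some $r\ge1$. Hence $f^r(V)\subset V$. Replace $f$ by $f^r$ and $x$ by a point of $V$, and use minimality again. ∎

We make this replacement from now on. Then every curve is visited with density zero, and so is every set $\{h\le M\}$. Indeed, put $m=[K:\mathbf C(t)]$. If $u\in K$ has degree at most $M$, the functions $t^iu^j$ with $i\le M$, $j\le m$ are linearly dependent over $\mathbf C$. This dependence is the vanishing of a Wronskian, and it implies $\deg u\le Mm$. So $\{h\le M\}\cap X(K)$ lies in a Kolchin closed set whose $K$-points have bounded height.

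Let $\mathcal U$ be the compact set of ultrafilters containing no set of density zero. We have just seen that its members are generic.

**Theorem 3.2.** *If $\mu<\lambda$ and $Z_\omega=\theta$ for some $\omega\in\mathcal U$, then $\theta$ is a fiber class.*

We first deduce the results of the introduction.

*Proof of Theorem 1.1.* Suppose that $a<f^N_*Z_\omega\cdot H<b$ for all $\omega\in\mathcal U$. By (2.2), $a<h_{n+N}/h_n<b$ outside a set of density zero. Then (3.1) places every limit point of $h_n^{1/n}$ in $[a^{1/N},b^{1/N}]$.

For a nef class $Z$ of degree one, (2.1) gives
$$\frac{\lambda_2^NH^2}{2\,f^{N*}H\cdot H}\le f^N_*Z\cdot H\le\frac{2\,f^{N*}H\cdot H}{H^2}.\tag{3.2}$$
So the limit points lie in $[\mu,\lambda]$, and we may assume $\mu<\lambda$.

Suppose that $\theta$ is not a fiber class. By Theorem 3.2 it is not in the compact set $\{Z_\omega:\omega\in\mathcal U\}$. Since $-(Z_\omega-\theta)^2\le2Z_\omega\cdot\theta$, the numbers $Z_\omega\cdot\theta$ are bounded away from zero. Theorem 2.1 then gives $f^N_*Z_\omega\cdot H\ge c\lambda^N$ uniformly for large $N$. Hence $\alpha_f(x)=\lambda$.

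If $\theta$ is the class of a fibration $\pi$, then $f^*\theta=\lambda\theta$ gives $\pi\circ f=g\circ\pi$ with $\deg g=\lambda$. When the heights of $\pi(x_n)$ are unbounded, they grow like $\lambda^n$, and again $\alpha_f(x)=\lambda$. Finally, in the exceptional case of the theorem every $Z_\omega$ is orthogonal, hence proportional, to the fiber class. So $f^N_*Z_\omega\cdot H=\mu^N$ and $\alpha_f(x)=\mu$. ∎

*Proof of Corollary 1.2.* Let $K=\mathbf C(C)$ and let $x$ be the generic point of $C$. Then $h_n=f^n_*[C]\cdot H$ is the degree in question. Cluster points of $f^n_*[C]/h_n$ are nef, so (3.2) gives the upper bound and settles the case $\mu=\lambda$. If $\mu<\lambda$ and $\theta$ is a fiber class, we conclude from $\theta\cdot f^n_*[C]=\lambda^n\theta\cdot[C]$. Assume that it is not.

If $h_n$ were bounded, a cluster point of $f^n_*[C]$ would be nef with integer coordinates, hence Cartier. Its pushforwards would have bounded degree, making it proportional to $\theta$. Then $\theta\cdot[C_n]=0$ for all $n$, contrary to Lemma 2.2. So Theorem 1.1 applies if the orbit of $x$ is dense over $k$.

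Otherwise the orbit enters a curve $\Gamma$ of some period $r$, not defined over $\mathbf C$. This is the generic member of a moving family of complex curves, whose class is nef and integral, hence Cartier. By Lemma 2.2 this class has positive intersection with $\theta$. Therefore $f^r|_\Gamma$ has degree $\lambda^r$, and the one-dimensional case applies. ∎

*Proof of Theorem 3.2 when $\mu<1$.* By (2.2), for each $j$ there is an $n$ with $h_n\ge j$ and $h_{n+i}\le h_n$ for $0\le i\le j$. Let $m_j$ maximize the height on $[0,n]$. For large $j$ we then have $h_{m_j+i}\le h_{m_j}$ for $-1\le i\le j$. Take a nonprincipal ultrafilter $\omega'$ on the set of the $m_j$.

If $\omega'$ is generic, the pushforwards of $Z_{\omega'}$ have bounded degree, so $Z_{\omega'}=\theta$. Then $Z_{\omega'-1}\cdot\theta=0$, and $Z_{\omega'-1}=\theta$ too. Thus $\mu=\lim_{\omega'}h_n/h_{n-1}\ge1$, a contradiction.

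Otherwise $\omega'$-most $x_n$ lie on an irreducible curve $C$. Its images are distinct curves, since the orbit is dense. Comparing heights on $C$ gives $1\le f^i_*[C]\cdot H\le C\cdot H$ for all $i$. A cluster point $Z$ of $f^i_*[C]$ is nef, and its pushforwards obey the same bounds. The upper bound makes $Z$ proportional to $\theta$, and the lower bound then contradicts $\mu<1$. ∎

## 4. Invariant fibrations

The rest of the paper derives a contradiction from the following hypothesis.

**(H)** *We have $1\le\mu<\lambda$ and $Z_\omega=\theta$ for a generic $\omega$, but $\theta$ is not a fiber class.*

The additional fact that $\omega\in\mathcal U$ is used only once, at the start of Section 5.

Hypothesis (H) passes to iterates. It also passes to a lift along $p:Y\dashrightarrow X$. The orbit lifts to the normalization of $X$ in $k(Y)$, and then, apart from finitely many terms, to any resolution. The new limit class is orthogonal, hence proportional, to the eigenclass $p^*\theta$. If $p^*\theta$ were a fiber class, so would $\theta$ be, by Lemma 2.2.

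Suppose that $f$ preserves a fibration $\pi:X\to S$ with connected general fiber $F$. Let $g$ be the base map, $e$ its degree, and $d$ the degree of $f$ on fibers. Since $F\cdot\theta>0$, we have $e=\mu$ and $d=\lambda>e$. In particular $F$ has genus at most one. Also $g$ has infinite order, because the orbit is dense. *There is no second invariant fibration*, since intersecting the two fiber classes would give $\lambda_2=\mu^2$.

For a horizontal curve $C$, let $r(C)$ be the ramification index of $f$ along $C$. Let $\nu(C)\in\mathbf N\cup\{\infty\}$ be the least common multiple of the ramification indices of all iterates of $f$ over $C$, and put $\Delta=\sum(1-1/\nu(C))C$. Call $\pi$ *Euclidean* if $\deg(K_F+\Delta|_F)\le0$.

**Proposition 4.1.** *Under (H), no invariant fibration is Euclidean.*

*Proof.* Suppose that $\pi$ is Euclidean. As $r(C)\nu(C)$ divides $\nu(f(C))$, we have $K_F+\Delta\le f^*(K_F+\Delta)$ on fibers. Taking degrees shows that both sides have degree zero and are equal. So the fiber maps are coverings of Euclidean orbifolds. Either $F$ has genus one, or it is rational with signature $(\infty,\infty)$, with signature $(2,2,2,2)$, or with three marked points.

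Consider first genus one and signature $(2,2,2,2)$. Each general fiber has an associated elliptic curve, and those over $s$ and $g(s)$ are isogenous. Suppose their $j$-invariant is nonconstant. The period map pulls the hyperbolic metric back to a $g$-invariant singular metric on $S$ of finite positive area. So $g$ is an automorphism preserving the finite singular set $\Sigma$. Gauss–Bonnet gives $\chi(S\setminus\Sigma)<0$, so $g$ has finite order, which is impossible. Hence $j$ is constant.

*Three or four marked points.* The marked fibers are all isomorphic and have finite automorphism group $\Gamma$. This gives a rational map $w:X\dashrightarrow F/\Gamma$. The orbifold has only finitely many self-coverings of degree $d$, so the fiber maps are constant in local trivializations. Thus $w$ defines a second invariant fibration, a contradiction.

*Genus one.* A multisection of degree $m$ identifies $\mathrm{Pic}^m$ of the generic fiber with its Jacobian $J$. The map $p\mapsto[mp]$ semiconjugates $f$ to a map $y\mapsto\varphi(y)+a$, where $\varphi:J\to g^*J$ is an isogeny of degree $d$.

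Take the Mordell–Weil groups of $J$ and $g^*J$ over $k(S)$, modulo sections of height zero and tensored with $\mathbf Q$. These are finite dimensional. The map $\varphi$ is an isomorphism between them that multiplies the Néron–Tate height by $d$, while $g^*$ multiplies it by $e\ne d$. So $g^*-\varphi$ is injective, hence bijective.

Choose $N\ge1$ and a section $P$ such that $c=\varphi P+Na-g^*P$ has height zero. In the coordinate $z=Ny-P$, the map is $z\mapsto\varphi(z)+c$. As $J$ is isotrivial, both $\varphi$ and $c$ are constant in local trivializations. We again obtain a second invariant fibration.

*Signature $(\infty,\infty)$.* If the marked curve is irreducible, make the base change to it, to which $f$ lifts. After passing to $f^2$ we may write $f(s,y)=(g(s),a(s)y^d)$. The divisors
$$\Xi_N=\sum_{0\le j<N}d^{-j-1}g^{j*}\operatorname{div}a$$
converge in the $\ell^1$ norm to a formal sum $\Xi$ of degree zero, with $(d-g^*)\Xi=\operatorname{div}a$.

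Suppose $\Xi$ has finite support. It is then rational, because $d-g^*$ is injective on real divisors. Since $S$ has genus at most one and $e\ne d^2$, the map $d-g^*$ is an isogeny of $\mathrm{Pic}^0(S)$. So $m\Xi=\operatorname{div}u$ for some $m\ge1$. Then $w=uy^m$ satisfies $w\circ f=cw^d$ with $c$ constant, and defines a second invariant fibration.

Suppose instead that the support is infinite. Choose a set $Q$ of five points $q$ with $0<|\Xi(q)|<1/4$, and write $x_n=(s_n,y_n)$. We have $y_{n+N}=A_N(s_n)y_n^{d^N}$, where $\operatorname{div}A_N=d^N\Xi_N$. Fix a large $N$. Let $b\in B$ be a place, outside a finite set depending on $N$, where the sections $s_n$ and $q$ meet transversally. Then
$$|\operatorname{ord}_by_{n+N}|=d^N\,|\Xi_N(q)+\operatorname{ord}_by_n|\ge d^N|\Xi(q)|/2.$$
Now $\deg y_{n+N}=O(h_{n+N})$ uniformly in $N$, and $h_{n+N}/h_n\to e^N$ along $\omega$. Letting $N$ grow, we see that the number of transversal intersections is $o(h_n)$.

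Let $h_S$ be a height of degree one on $S$, so that $h_S(s_n)/h_n\to F\cdot\theta>0$. The number $N^{(1)}(Q,s_n)$ of places where $s_n$ meets $Q$ is therefore at most $(5/2+o(1))h_S(s_n)$. But Yamanoi's inequality [Ya, Theorem 5] says that for each $\varepsilon>0$ and all $s\in S(K)\setminus Q$,
$$h_{K_S+Q}(s)\le N^{(1)}(Q,s)+\varepsilon h_S(s)+O_\varepsilon(1).$$
Since $\deg(K_S+Q)\ge3$, this is a contradiction. ∎

**Corollary 4.2.** *Assume (H) and let $\pi$ be an invariant fibration. Then $f$ preserves no other foliation. Moreover, no nonzero rational section $\eta$ of $K_{X/S}^{\otimes j}$, $j\ge1$, satisfies $f^*\eta\in k(S)\eta$.*

*Proof.* In either case we construct a rational valued function $\alpha$ on horizontal curves, equal to $1$ with finitely many exceptions, such that
$$\alpha(C)=r(C)\,\alpha(f(C)).\tag{4.1}$$
Given $\eta$, take $\alpha(C)=1+\operatorname{ord}_C\eta/j$. Given a foliation, let $\partial$ be the vector field tangent to it with $\partial s=1$, for a nonconstant $s\in k(S)$. Take $\alpha(C)=\max\{0,-\operatorname{ord}_C(\partial u/u)\}$, where $u$ is a local equation of $C$. This vanishes only on leaves. There are finitely many algebraic leaves by Jouanolou's theorem, since the foliation is not a fibration.

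By (4.1), $K_F+\sum(1-\alpha(C))C$ is invariant under $f^*$, so it has degree zero on fibers. The divisor $D=\sum\max\{\alpha(C)-1,0\}C$ satisfies $D\ge f^*D$, so $D=0$ and $\alpha\le1$.

If $\alpha(C)>0$, the ramification indices of the iterates over $C$ are thus bounded. Some preimage of $C$ therefore has $\alpha=1$, and $1/\alpha(C)$ is an integer. The same holds for every preimage of $C$, so $\nu(C)$ divides $1/\alpha(C)$. Hence $1/\nu\ge\alpha$ everywhere, and $\pi$ is Euclidean. This contradicts Proposition 4.1. ∎

**Corollary 4.3.** *Under (H), no lift of $f$ is an affine endomorphism of an abelian surface or of $\mathbf G_m^2$. Hence if $f$ preserves a foliation, some lift preserves a fibration.*

*Proof.* Let $\varphi$ be the linear part of such an endomorphism. If its minimal polynomial over $\mathbf Q$ is reducible, the image of a proper factor evaluated at $\varphi$ is an invariant one-dimensional subgroup. Its cosets form a Euclidean fibration, which is excluded.

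Otherwise $\mathbf Q[\varphi]$ is a field and $\varphi-1$ is an isogeny, so we may assume $f=\varphi$. A point $z$ of the orbit has positive canonical height $\hat h$. On $\mathbf Q[\varphi]\otimes\mathbf R$, the function $\psi\mapsto\hat h(\psi z)$ is a norm in the case of $\mathbf G_m^2$, and a positive definite quadratic form in the abelian case. In both cases $\hat h(f^nz)\asymp f^{n*}H\cdot H\asymp\lambda^n$. This contradicts $\lim_\omega h_{n+N}/h_n=\mu^N$ for large $N$. The last assertion follows from Theorem 2.3. ∎

## 5. Differential equations

Write $\theta=\theta_X-\sum a_iE_i$, and set
$$\kappa=\sup_{X'}K_{X'}\cdot\theta=K_X\cdot\theta+\sum a_i\in\mathbf R\cup\{+\infty\}.$$

**Theorem 5.1.** *Assume (H) with $\omega\in\mathcal U$. If $\kappa>0$, then $\theta$ is Cartier.*

Choose a transcendence basis $s,y$ of $k(X)$. In the polynomial ring $R=k(X)[\dot s,\dot y]$, put $\dot u=u_t+u_s\dot s+u_y\dot y$ for $u\in k(X)$. The rule $f^*\dot u=(f^*u)^{\cdot}$ extends $f^*$ to $R$. It acts on the variables by an invertible affine substitution.

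Let $I\subset R$ be the prime ideal of polynomials that vanish at $(x_n,s(x_n)',y(x_n)')$ for $\omega$-most $n$. By Lemma 3.1, $f^*I\subset I$.

The first step uses symmetric differentials as in [Bo] and [Vo]. The equality $\theta^2=0$ takes the place of any hypothesis on Chern numbers.

**Lemma 5.2.** *If $\kappa>0$, then $I\ne0$.*

*Proof.* Blow up so that $K_X\cdot\theta=4\varepsilon>0$. Let $\mathcal X\to B$ be a smooth projective threefold with generic fiber $X$, and put $\mathcal E=\Omega^1_{\mathcal X}|_X$. This bundle has rank three and $c_1(\mathcal E)=K_X$. Choose $a$ such that $\mathcal E(aH)$ is globally generated.

For large $T$, the class $A=T\theta-\varepsilon H$ satisfies
$$A\cdot\theta<0,\qquad A\cdot H>aH^2,\qquad v:=c_1(\mathcal E)^2-c_2(\mathcal E)+4K_X\cdot A+6A^2>0.$$
Indeed $v=16\varepsilon T-12\varepsilon T+O(1)$. These conditions are open in $L^2$, so we may replace $A$ by a $\mathbf Q$-divisor on a model $X'$.

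For divisible $m$, Riemann–Roch on $X'$ gives
$$\chi(\mathrm{Sym}^m\mathcal E\otimes\mathcal O(mA))=vm^4/24+O(m^3).$$
The bundle $\mathrm{Sym}^m\mathcal E^\vee$ embeds in a sum of copies of $\mathcal O(maH)$. So $H^2$ vanishes for large $m$ by Serre duality, and there is a nonzero section.

Evaluate this section on the derivative of $x_n:B\to\mathcal X$. The result is a section of a line bundle on $B$ of degree $mh_A(x_n)+O(1)$. For $\omega$-most $n$ this degree is negative, so the result is zero. Dividing our section by $dt^m$ gives a nonzero element of $I$. ∎

We next study solutions of first order systems. Let $Y$ be a smooth projective variety over $K$, and $\delta$ a derivation of $k(Y)$ extending $d/dt$. A point $z$ is *horizontal* if $\delta$ is regular at $z$ and $(\delta u)(z)=u(z)'$ for all $u\in\mathcal O_z$. For regular $\delta$ this means $\delta\mathfrak m_z\subset\mathfrak m_z$.

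Fix $p\in Y(K)$, with maximal ideal $\mathfrak m$. For another point $z\in Y(K)$, let $m_b$ be the order of contact at $b\in B$ of the sections $z$ and $p$ in a fixed model. Put $v_b(u)=\operatorname{ord}_bu(z)$.

The symbol $c_b$ denotes nonnegative constants, independent of $z$, that vanish outside a finite set of *bad* places. The constants and the set may be enlarged as we go, and the zeros and poles of $dt$ are always bad. Whenever $m_b>c_b$, a given $u\in\mathfrak m^j$ satisfies $v_b(u)\ge jm_b-c_b$, and given local coordinates satisfy $\min v_b(u_i)\le m_b+c_b$.

**Lemma 5.3.** *If $p$ is horizontal, then $\sum_bm_b$ is bounded as $z\neq p$ ranges over the horizontal points of $Y(K)$.*

*Proof.* At a good place with $m_b>0$, differentiating a coordinate of order $m_b$ gives order $m_b-1$. This is impossible because $\delta\mathfrak m\subset\mathfrak m$.

For the bad places, let $u$ represent a cyclic vector of the differential module $\mathfrak m/\mathfrak m^2$. Then $Lu\in\mathfrak m^2$ for a nonzero linear differential operator $L$ over $K$. If $m_b$ is large, we have $|v_b(u)-m_b|\le c_b$ and $v_b(Lu)\ge2m_b-c_b$. But $L$ shifts orders at $b$ by a fixed amount, except at the finitely many roots of its indicial polynomial. So $m_b$ is bounded. ∎

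When $Y$ is a curve, this bounds the heights of horizontal points, as in [Er].

**Lemma 5.4.** *If $\kappa>0$, the ideal $I$ is maximal.*

*Proof.* Otherwise $I=(P)$ with $P$ of degree $m\ge1$, and $f^*P\in k(X)^*P$. The top homogeneous part $P_m$ defines an invariant web. An iterate of $f$ lifts to a component of this web in $\mathbf P(TX)$, where it preserves a foliation. By Corollary 4.3 we may pass to a lift that preserves a fibration $\pi:X\to S$. The polynomial $P$ still vanishes along $\omega$ and is still invariant up to a factor. Choose the basis with $s\in k(S)$.

If $P_m$ has factors $\dot y-\phi_i\dot s$, the average of the slopes $\phi_i$ defines a second invariant foliation, because $f$ acts affinely on slopes. So by Corollary 4.2 we may assume $P_m=\dot s^m$. Then $f^*P\in k(S)P$.

If $P$ involves $\dot y$, let $a\dot y^j\dot s^i$ be its term with $j$ maximal and then $i$ maximal. Comparing coefficients shows that $\eta=a\,dy^j$ satisfies $f^*\eta\in k(S)\eta$ on fibers. This too contradicts Corollary 4.2.

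So $P$ is a monic polynomial in $\dot s$. The $k(S)$-span of its coefficients is stable under $f^*$. Since $f^*$ multiplies degrees on fibers by $d\ge2$, the coefficients lie in $k(S)$. Thus $\omega$-most of the points $\pi(x_n)$ lift to horizontal $K$-points of a fixed finite cover of $S$. Their heights are bounded by Lemma 5.3, contradicting $F\cdot\theta>0$. ∎

The next proof exploits high contact with formal invariant curves, as in McQuillan's work on entire leaves [Mc].

**Proposition 5.5.** *If $Y$ is a surface, every limit class $Z$ of a sequence of horizontal points of $Y(K)$ is Cartier.*

*Proof.* Near $p$, put $\partial=\rho\delta$, where $\rho\in\mathcal O_p$ is the minimal denominator of $\delta$. Call $p$ *singular* if $\rho\in\mathfrak m$ and $\partial\mathfrak m\subset\mathfrak m$. There are finitely many singular points. The derivation $\delta$ defines a foliation by curves on a threefold over $B$. By Theorem 2.4 we may therefore assume that $\partial$ is non-nilpotent on $\mathfrak m/\mathfrak m^2$ at each singular point.

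We use the following test. Suppose that for every $N$ there are $u_1,u_2\in\mathfrak m\setminus\mathfrak m^2$ such that all horizontal $z$ satisfy
$$\max_iv_b(u_i)\ge Nm_b-c_b\qquad\text{whenever }m_b>c_b.\tag{5.1}$$
Then $p$ is not a base point of $Z$. Indeed, the ideal $(u_i)+\mathfrak m^N$ defines an exceptional Cartier divisor $F_i$ with $F_i^2=-N$. Summing local heights and applying Cauchy–Schwarz gives
$$N\,(Z\cdot E_p)\le Z\cdot(F_1+F_2)\le2\sqrt{NZ_Y^2},$$
and $N$ is arbitrary.

*Nonsingular points are not base points.* For horizontal $p$ this follows from Lemma 5.3. Otherwise $\partial u$ is a unit for some $u\in\mathfrak m$. The identity $(\partial u)(z)=\rho(z)u(z)'$ gives $m_b\le1+c_b$, and even $m_b\le c_b$ if $\rho\in\mathfrak m$. If $\rho$ is a unit, solve order by order for $u_1\in\mathfrak m\setminus\mathfrak m^2$ with $\partial u_1\in\mathfrak m^N$. Then (5.1) holds.

Now let $p$ be singular, with eigenvalues $\alpha_1\ne0$ and $\alpha_2$ in $K$. Call it *resonant* if one eigenvalue is a positive integer multiple of the other.

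*Nonresonant points are not base points.* Nonresonance lets us solve order by order for coordinates $u_1,u_2$ with
$$\partial u_i\in\alpha_iu_i+\mathfrak mu_i+\mathfrak m^{N+1}.$$
Suppose that (5.1) fails at $b$, and put $j_i=v_b(u_i)$. Then
$$\operatorname{ord}_b\Big(\rho(z)\frac{u_i(z)'}{u_i(z)}-\alpha_i\Big)\ge m_b-c_b.$$
As $\alpha_1\neq0$ and $\rho\in\mathfrak m$, this forces $m_b\le1+c_b$. At a good place it also gives $(\alpha_2/\alpha_1)(b)=j_2/j_1$, where $\min j_i=1$ and $\max j_i<N$. By nonresonance this happens only on a finite set of places independent of $z$. Declaring them bad gives (5.1).

It remains to blow up a resonant point, with eigenvalues $(\alpha,j\alpha)$.

- If $j\ge2$, the new singular points have eigenvalues $(\alpha,(j-1)\alpha)$ and $(j\alpha,(1-j)\alpha)$.
- If $j=1$ and the linear part is a Jordan block, there is one new singular point, with eigenvalues $(\alpha,0)$.
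- If the linear part is scalar, there is no new singular point.

So finitely many blowups remove all resonant points, and $Z$ has no base point on the resulting model. ∎

*Proof of Theorem 5.1.* By Lemma 5.4, $R/I$ is the function field of a surface $Y$ generically finite over $X$. It embeds in the ultrapower $k^\omega$ and contains the derivatives of all elements of $k(X)$, so it is a differential subfield. For $\omega$-most $n$, the point $(x_n,s(x_n)',y(x_n)')$ is therefore a horizontal point of $Y(K)$. The limit class of these points is Cartier by Proposition 5.5, and its pushforward to $X$ is a positive multiple of $\theta$. ∎

## 6. Galois closures

By Theorem 5.1, it remains to contradict (H) when $\kappa\le0$ or $\theta$ is Cartier. We assume this throughout the section. In particular $\kappa$ is finite.

**Lemma 6.1.** *We have $\kappa\ge0$.*

*Proof.* We use the Miyaoka–Mori theorem [Ko, II.5.8]. It says that if $M$ is nef on a smooth surface $X'$ and $K_{X'}\cdot C<0$, then each point of $C$ lies on a rational curve $\Gamma$ with $M\cdot\Gamma\le4(M\cdot C)/(-K_{X'}\cdot C)$.

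Suppose $\kappa<0$. Given $\varepsilon>0$, choose $X'$ with $\theta_{X'}^2\le\varepsilon$, and put $M=H+\theta_{X'}/\varepsilon$. Take $C$ very ample, through a very general point, with class close to the ray of $\theta_{X'}$. We obtain a moving curve $\Gamma$ with $H\cdot\Gamma\le c$ and $\theta\cdot\Gamma\le c\varepsilon$, where $c=9/|\kappa|$.

For two such curves, (2.1) gives $(\Gamma_1+\Gamma_2)^2\le8c^2\varepsilon$. This integer vanishes once $\varepsilon$ is small. From then on all the classes $\Gamma$ are proportional, and letting $\varepsilon\to0$ gives $\theta\cdot\Gamma=0$. So $\theta$ is proportional to $\Gamma$, and is a fiber class by Lemma 2.2. This contradicts (H). ∎

Let $W_n\to X$ be a smooth model of the Galois closure of $f^n$. Call a curve $C$ *null* if $\inf_{X'}\theta\cdot[C]_{X'}=0$.

**Proposition 6.2.** *No $W_n$ is of general type, and every branch curve of $f^n$ is null.*

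*Proof.* Let $D_{X'}$ be the branch curve of $f^n$ on a model $X'$ of the target. If $W_n$ is of general type, then $K_{W_n}-cH$ is pseudoeffective for some $c>0$, and this persists on higher models. Pushing forward shows that
$$K_{X'}+D_{X'}-cH\quad\text{is pseudoeffective for every }X'.\tag{6.1}$$

Suppose first that $\theta$ is Cartier. By Lemma 2.2 we may assume that $\theta$ is determined on $X$ and that the curves orthogonal to it form a normal crossing divisor $D$. Intersecting the ramification formula with $f^{n*}\theta$ gives
$$\lambda^n\kappa\ge\lambda_2^n\kappa+D_X\cdot\theta.$$
As $\kappa\ge0$ and $\lambda_2\ge\lambda$, we get $D_X\subset D$.

Since $f^*\theta=\lambda\theta$, the map $f$ sends curves outside $D$ to curves outside $D$. So $f^*$ preserves each space $H^0(m(K_X+D))$. If $K_X+D$ were big, $f$ would be birational. Thus (6.1) fails.

Now suppose $\kappa=0$. Choose $X'$ so that $D_{X'}$ has normal crossings and $K_{X'}\cdot\theta\ge-\varepsilon$. Then $\theta=\theta_{X'}-\sum a_iE_i$ with $\sum a_i\le\varepsilon$. Let $p:Y\to X'$ be the minimal resolution of the finite normal cover defined by $f^n$, and put $m=\lambda_2^n$.

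We claim that $K_Y\cdot p^*E_i\le c_m$, for a constant depending only on $m$. If $E_i$ lies over $q\in X'$, then $0\le(p^*E_i)_Y\le(p^*E_q)_Y$ as divisors. These are supported on exceptional curves of a minimal resolution, on which $K_Y$ has nonnegative degree. Hence $K_Y\cdot p^*E_i\le K_Y\cdot p^*E_q$. The latter depends only on the analytic type of the cover over $q$. There are finitely many types of degree $m$ with normal crossing branch locus, so the claim follows.

As $Y$ is birational to the source of $f^n$,
$$0=\lambda^n\kappa\ge K_Y\cdot p^*\theta\ge-m\varepsilon+D_{X'}\cdot\theta-c_m\varepsilon.$$
So $(K_{X'}+D_{X'})\cdot\theta\le D_{X'}\cdot\theta\le(m+c_m)\varepsilon$. Letting $\varepsilon\to0$ shows that branch curves are null and that (6.1) fails. ∎

The next lemma tests the adjoint class of a curve against $\theta$. This device was used for invariant curves of birational maps in [DJS, §3].

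**Lemma 6.3.** *If the $C_j$ are reduced null curves with $\deg C_j\to\infty$, then $[C_j]/\deg C_j\to\theta$ weakly.*

*Proof.* Let $C=C_j$ have multiplicities $m_i$ and normalization $\tilde C$. Put
$$A=K_X+C-\sum_{m_i\ge2}(m_i-1)E_i.$$
Since $C$ is null, $A\cdot\theta=K_X\cdot\theta+\sum_{m_i\ge1}a_i\le\kappa$. By the genus formula,
$$A^2\ge(K_X+C)^2-\sum m_i(m_i-1)=K_X\cdot(K_X+C)+\deg K_{\tilde C}\ge-c\deg C.$$
So $v=A/\deg C-\theta$ has $v\cdot H\to0$ and $v^2\ge-o(1)$. By the Hodge index theorem, $v\to0$ in $L^2$. Finally, $[C]-A$ has bounded intersection with each fixed Cartier class. ∎

Let $L=k(X)$, extend $f^*$ to an automorphism $\sigma$ of $\overline L$, and put $L_n=\sigma^{-n}L$. The Galois closure of $L_n/L$ is $M_n=k(W_n)$. Both $M_n$ and $\sigma^{-1}M_n$ lie in $M_{n+1}$. Put $M=\bigcup M_n$ and $G=\mathrm{Gal}(M/L)$.

**Lemma 6.4.** *Every $W_n$ is rational.*

*Proof.* Otherwise all large $W_n$ are irrational, with the same Kodaira dimension, which is at most one. They are not birational to K3 or Enriques surfaces for large $n$, because finite automorphism groups of those surfaces have bounded order.

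Suppose they are all irrational ruled, all properly elliptic, or all bielliptic. Each has a canonical fibration with fibers of genus at most one: the ruling, the Iitaka fibration, or the Albanese map. Dominant maps between them respect these fibrations. The inclusions of $M_n$ and $\sigma^{-1}M_n$ in $M_{n+1}$ thus show that they descend to a single $f$-invariant fibration of $X$. By the Riemann–Hurwitz formula on the fibers of the $W_n$, it is Euclidean. This contradicts Proposition 4.1.

In the remaining case the $W_n$ are birational to abelian surfaces. Their regular one-forms make up a two-dimensional space $V\subset\Omega^1_{\overline L}$, independent of $n$, with $\sigma V=V$. Let $L'$ be the smallest extension of $L$ over which the forms in $V$ are defined. It is the function field of a quotient of $W_n$ by translations, hence of an abelian surface. Minimality gives $\sigma L'\subset L'$. So $f$ lifts to that surface, contrary to Corollary 4.3. ∎

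**Lemma 6.5.** *There is a lift of $f$ to a surface $Y$, with $k(Y)\subset M$, all of whose iterates are Galois with abelian group.*

*Proof.* By Serre's theorem [Se, Theorem 5.3], finite subgroups of the plane Cremona group have abelian subgroups of bounded index. By Lemma 6.4 and compactness, $G$ has an open abelian subgroup. Let $A\subset G$ consist of the elements with open centralizer. It is an open subgroup with open center, so $[A,A]$ is finite by Schur's theorem. Put $L'=M^A$.

The restriction map $\mathrm{Gal}(M/L_1)\to\mathrm{Gal}(\sigma^{-1}M/L_1)\cong G$ is surjective. It therefore preserves the property of having open centralizer, and so $\sigma^{-1}L'\subset L'L_1$. But
$$[\sigma^{-1}L':L_1]=[L':L]\ge[L'L_1:L_1].$$
Hence $L'\subset\sigma^{-1}L'$, and $f$ lifts to a model $Y$ of $L'$.

Put $L_n'=\sigma^{-n}L'$. The subgroup $A_n=\mathrm{Gal}(M/L'_n)$ of $A$ surjects onto $\mathrm{Gal}(\sigma^{-n}M/L'_n)\cong A$. So $[A_n,A_n]$ has at least as many elements as the finite group $[A,A]$, and the two are equal. Thus $A_n\supset[A,A]$, and $L'_n/L'$ is abelian. ∎

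*End of the proof of Theorem 3.2.* Denote this lift again by $f$, and let $p:Y\to X$ be the projection. The surface $Y$ is rational, being dominated by some $W_n$. Let $D_j\subset Y$ be the branch curve of $f^j$, so that $D_{j-1}\subset D_j$. We claim that these curves stabilize.

Suppose instead that $\deg D_j\to\infty$, where degrees are taken with respect to an ample class $H_Y$. The curves $p(D_j)$ ramify in $M$, so they are null by Proposition 6.2. Their degrees are comparable to $\deg D_j$. By Lemma 6.3, every cluster point of $[D_j]/\deg D_j$ is orthogonal, hence proportional, to $p^*\theta$. Therefore
$$[D_j]\cdot f_*H_Y=(\lambda+o(1))\deg D_j.$$
On the other hand, $f^j$ is Galois. So a noncritical curve that $f$ maps into $D_j$ must lie in $D_{j-1}$. This gives
$$[D_j]\cdot f_*H_Y\le\deg D_{j-1}+O(1)\le\deg D_j+O(1),$$
which contradicts $\lambda>1$ and proves the claim.

So $L'_\infty=\bigcup L'_n$ is unramified over a Zariski open set $U\subset Y$. Its Galois group $\Gamma$ over $L'$ is infinite, abelian and topologically finitely generated, and its order involves only primes dividing $\lambda_2$. Hence $V=\mathrm{Hom}_{\rm cont}(\Gamma,\mathbf Q_\ell)$ is nonzero for some $\ell$. As $Y$ is rational, Kummer theory gives
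$$V\subset H^1(U,\mathbf Q_\ell)=(\mathcal O(U)^*/k^*)\otimes\mathbf Q_\ell\subset(k(Y)^*/k^*)\otimes\mathbf Q_\ell.$$
We have $f^*V\subset V$, because $\sigma L'_\infty=L'_\infty$. Embed $\mathbf Q_\ell$ in $k$ and take the logarithmic derivative of an eigenvector of $f^*$ on $V\otimes k$. This is a nonzero rational one-form, and it defines an invariant foliation.

By Corollary 4.3, a further lift, with function field $L''$, preserves a fibration. Choose $\sigma$ to extend the action of this lift. The fields $(\sigma^{-n}L'')L'_\infty$ increase with $n$ and have the same finite degree over $L'_\infty$, so they all equal $L''L'_\infty$. This is an abelian extension of $L''$. The iterates of the new lift are therefore Galois as well.

Their fiber maps are thus Galois coverings by curves of genus at most one, so the fibration is Euclidean by Riemann–Hurwitz. This contradicts Proposition 4.1. Hypothesis (H) is therefore impossible for $\omega\in\mathcal U$, which proves Theorem 3.2. ∎
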